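\documentclass{article}

\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}{Definition}

\providecommand{\R}{\mathbb{R}}
\providecommand{\Z}{\mathbb{Z}}
\providecommand{\F}{\mathbb{F}}
\providecommand{\T}{\mathbb{T}}
\providecommand{\E}{\mathbb{E}}

\title{Volumes spanned by monochromatic right simplices in $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Graham \cite{G80} proved that for every $r$ there is a number $T(r)$ such that every $r$-coloring of $\Z^2$ contains a monochromatic axis-parallel right triangle of area exactly $T(r)$. He asked whether his bound, an iterated van der Waerden number, can be replaced by a reasonable one. We prove that the least such number satisfies $\exp(cr^2)\leq 2T(r)\leq \exp(r^C)$. The upper bound holds in a density form and in every dimension, and it solves a problem of Kova\v{c} \cite{K26} on arbitrary colorings of a cube. The proof uses a group action, as does the work on volume types by Galo and McDonald \cite{GM21}.
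\end{abstract}

\section{Introduction}

Much of Ramsey theory asks how large a colored set must be before a given pattern is forced to appear in one color. For patterns specified by their volume, the starting point is a theorem of Graham \cite{G80}. Answering a question of Gurevich, he showed that every finite coloring of the plane contains a monochromatic triangle of area $1$. His proof takes place in the integer lattice, produces right triangles, and extends to higher dimensions. To describe it we make the following definition, in which $e^1,\dots,e^d$ are the standard basis vectors.

\begin{dfn}
A \textbf{corner} is a configuration
\[
(x,\ x+a_1e^1,\ \dots,\ x+a_de^d)
\]
with all $a_i\neq 0$. Its \textbf{determinant} is $a_1\cdots a_d$. For $d,r\geq 2$, let $T_d(r)$ be the least positive integer $t$ such that every coloring of $\Z^d$ with $r$ colors contains a monochromatic corner of determinant $\pm t$.
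\end{dfn}

A corner of determinant $t$ in $\R^d$ is the vertex set of a right simplex of volume $|t|/d!$. Graham's theorem says that $T_d(r)$ exists. His argument removes one color at a time and applies van der Waerden's theorem at each step. Even with the bounds of Gowers \cite{Gow01}, this gives a tower of exponentials whose height grows with $r$. Dumitrescu and Jiang \cite{DJ10} found a shorter argument for simplices that need not be right-angled, which also relies on van der Waerden's theorem. In the other direction, coloring by $x_1$ modulo $q\leq r$ gives the standard lower bound
\[
T_d(r)\geq \operatorname{lcm}(1,\dots,r)=e^{(1+o(1))r}.
\]
Graham \cite[p.~97]{G80} asked whether his theorem holds with bounds of reasonable size. \\

Kova\v{c} \cite[Problem 1]{K26} posed the following continuous form of this question. Given $n\geq m\geq 2$, is there a reasonable bound on the number $R$ such that every $r$-coloring of $[0,R]^n$ contains a monochromatic right $m$-simplex of unit volume? He showed that $R=\exp(C_mr^{9m^2})$ suffices if the coloring is measurable and $n\geq m+1$. In the plane, Bulj and Kova\v{c} \cite{BK26} proved that a measurable subset of $[0,R]^2$ with no corner of determinant $1$ has density $O((\log\log R/\log R)^{1/4})$, using a variant of the smoothing inequality of Christ, Durcik, and Roos \cite{CDR21}. These arguments rest on Lebesgue measure and do not apply to arbitrary colorings or to the lattice. There the obstacle is that the legs of a corner of determinant $t$ must divide $t$, so the set of admissible legs is extremely sparse. \\

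Our first theorem answers both questions. We write $[N]=\{1,\dots,N\}$.

\begin{thm}
\label{thm: coloring}
For every $d\geq 2$ there is a constant $C_d$ such that the following hold for all $r\geq 2$.
\begin{enumerate}[(i)]
\item There is a positive integer $t\leq \exp(r^{C_d})$ such that every $r$-coloring of $[t]^d$ contains a monochromatic corner of determinant $t$. In particular, $T_d(r)\leq \exp(r^{C_d})$.
\item If $n\geq d$ and $R\geq d\exp(r^{C_d})$, then every $r$-coloring of $[0,R]^n$, measurable or not, contains the vertices of a monochromatic right $d$-simplex of unit volume.
\end{enumerate}
\end{thm}

The corner can always be found in the largest color class. This is the content of our next theorem.

\begin{thm}
\label{thm: density}
For every $d\geq 2$ there is a constant $C_d$ with the following property. For each $0<\alpha\leq 1/2$ there is a positive integer $t_0\leq \exp(\alpha^{-C_d})$ such that, whenever $t$ is a positive multiple of $t_0$ and $N\geq t$, every set $E\subset [N]^d$ with $|E|\geq \alpha N^d$ contains a corner of determinant $t$.
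\end{thm}

Our approach has a parallel in the Falconer theory of point configurations. Following Elekes and Sharir \cite{ES11} and Greenleaf, Iosevich, Liu, and Palsson \cite{GILP15}, Galo and McDonald \cite{GM21} studied the volumes spanned by a fractal set through the action of $\text{SL}_d(\R)$. They observed that configurations with the same volumes form a single orbit, so that the relevant count becomes an integral over the group. They then split that integral by frequency and controlled the high frequencies with a smoothing estimate. Our argument has a similar outline, with the diagonal subgroup of $\text{SL}_2$. Haar measure is of no use for counting lattice corners, so we replace it by a measure on the divisors of $t$ that is nearly invariant under a polynomial number of dilations. It is convenient to do this modulo a large prime.

\begin{dfn}
The \textbf{height} of a nonzero rational number $a/b$ in lowest terms is $\max(|a|,|b|)$. Let $H$ be a positive integer and let $P>H$ be prime. A probability measure $\nu$ on $\F_P^*$ is \textbf{$H$-invariant} if
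\[
\sum_{\lambda\in\F_P^*}|\nu(\rho\lambda)-\nu(\lambda)|\leq \frac1H
\]
for every nonzero rational $\rho$ of height at most $H$.
\end{dfn}

\begin{thm}
\label{thm: count}
There are absolute constants $c,C>0$ with the following property. Let $P>H$ be prime, let $\nu$ be $H$-invariant, and let $t\in\F_P^*$. Then every set $E\subset\F_P^2$ with $|E|=\alpha P^2$ satisfies
\[
\frac{1}{P^2}\sum_{\lambda\in\F_P^*}\sum_{x\in\F_P^2}\nu(\lambda)\,1_E(x)\,1_E(x+\lambda e^1)\,1_E(x+t\lambda^{-1}e^2)\geq \alpha^3-CH^{-c}.
\]
\end{thm}

The error term does not depend on $P$, and the support of $\nu$ may have bounded size as $P\to\infty$. For the uniform measure on $\F_P^*$, patterns of this kind have been studied with algebraic geometry, beginning with Bourgain and Chang \cite{BC17}; see \cite{BK26} for later work, including Lim's on rational corners. \\

Several ingredients of the proof have precedents. Averaging over dilations to make correlations scale invariant is familiar from strongly stationary systems \cite{F04} and from the multiplicative F{\o}lner sets in \cite{FH17}. The diagonal dilations are also used in \cite{BK26}, and we bound the main term by a H\"older argument of the kind found there and in \cite{Chu11}. The box norm inequality is standard since \cite{Gow01}. The step we believe to be new is to rescale \emph{between} two applications of Cauchy--Schwarz, by a factor that depends on the summation variables. This turns the hyperbola $ab=t$ into a one-dimensional quadratic pattern. \\

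Our last theorem shows that an exponential bound for $T_d(r)$ is necessary, and that the lower bound $\operatorname{lcm}(1,\dots,r)$ is not the truth.

\begin{thm}[Sharpness]
\label{thm: sharpness}
For every $d\geq 2$ there is $c_d>0$ such that $T_d(r)\geq \exp\big(c_d\,r^{d/(d-1)}\big)$ for all $r\geq 2$.
\end{thm}

Thus $\log T_d(r)$ lies between two fixed powers of $r$. We do not determine the best exponent, and we make no claim that the bound on $R$ in Theorem \ref{thm: coloring}(ii) is optimal. For measurable colorings, the exponents in \cite{K26,BK26} are much smaller than ours. \\

Throughout, $\E$ denotes an average, $e(x)=e^{2\pi ix}$, and $\|x\|_\T$ is the distance from $x$ to the nearest integer. The constants implied by $\lesssim$ and $O(\cdot)$ are absolute.

\section{The group action framework}

We first construct the nearly invariant measures. For an integer $H\geq 2$, let
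\[
t_H=\prod_{\substack{p\leq H\\ p\text{ prime}}}p^{4H^2}.
\]
Since the product of the primes up to $H$ is at most $4^H$, we have $H<t_H\leq 4^{4H^3}$.

\begin{lem}
\label{lem: divisors}
Let $P>H$ be prime, and let $a$ be chosen uniformly from the positive and negative divisors of $t_H$. Then the distribution of $a$ modulo $P$ is $H$-invariant.
\end{lem}

\begin{proof}
The sign of $a$ and its exponents are independent, and each exponent is uniform in $\{0,\dots,4H^2\}$. If $\rho=\pm\prod p^{v_p}$ has height at most $H$, then only primes $p\leq H$ occur and $\sum|v_p|\leq 2\log_2H$. Hence the $\ell^1$ distance between the distributions of $a$ and $\rho^{-1} a$ is at most
\[
\frac{2\sum|v_p|}{4H^2+1}\leq\frac{\log_2H}{H^2}\leq \frac1H.
\]
Reduction modulo $P$ does not increase this distance.
\end{proof}

For the rest of this section and in Section 3, we fix $P,H,\nu,t$ as in Theorem \ref{thm: count}. Set
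\[
U=\lfloor H^{1/700}\rfloor,\qquad W=U^{100},
\]
so that $W^7\leq H$. We assume that $U$ exceeds a sufficiently large absolute constant. Rational numbers with denominator prime to $P$ are identified with their residues when they act on $\F_P$. Every integer that we divide by will be a product of nonzero integers of absolute value at most $H$, so this is always legitimate. \\

Let $g_\lambda=\operatorname{diag}(\lambda,\lambda^{-1})\in\text{SL}_2(\F_P)$. The map $y\mapsto g_\lambda y+x$ sends a corner with legs $(a_1,a_2)$ to one with legs $(\lambda a_1,\lambda^{-1}a_2)$. Hence two corners in $\F_P^2$ have the same determinant if and only if one is the image of the other under such a map, and the map is then unique. The corners of determinant $t$ are therefore parametrized by the group
\[
\Omega=\{(\lambda,x):\lambda\in\F_P^*,\ x\in\F_P^2\}.
\]
We give $\Omega$ the product of $\nu$ and the uniform probability measure on $\F_P^2$. The symbols $\int$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ refer to this measure unless we say otherwise. For a function $F$ on $\Omega$, define its translates and dilates by
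\[
F[u,v](\lambda,x)=F\big(\lambda,\ x+(\lambda u,\ t\lambda^{-1}v)\big),\qquad D_\rho F(\lambda,x)=F(\rho\lambda,x).
\]
Translations compose additively and preserve the measure. Directly from the definitions,
\begin{equation}
\label{eq: commute}
D_\rho\big(F[u,v]\big)=(D_\rho F)[\rho u,\ v/\rho].
\end{equation}
If $\rho$ has height at most $H$ and $|F|\leq 1$ everywhere, then $H$-invariance gives
\begin{equation}
\label{eq: invariance}
\left|\int D_\rho F-\int F\right|\leq \frac1H.
\end{equation}
If $f(\lambda,x)=1_E(x)$, then $D_\rho f=f$, and the quantity in Theorem \ref{thm: count} is
\begin{equation}
\label{eq: count}
\int f\cdot f[1,0]\cdot f[0,1].
\end{equation}
The pieces into which we split $f$ will be only approximately fixed by dilations, so we introduce the following class.

\begin{dfn}
A function $F:\Omega\to[-1,1]$ is \textbf{balanced} if $\|D_\rho F-F\|_2\leq 1/W$ for every nonzero rational $\rho$ of height at most $W^3$.
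\end{dfn}

\begin{lem}
\label{lem: rescale}
Let $F_1,\dots,F_k$ be balanced and let $\rho$ have height at most $W^3$. Then for all $u_i,v_i\in\F_P$,
\[
\left|\int\prod_{i=1}^kF_i[u_i,v_i]-\int\prod_{i=1}^kF_i[\rho u_i,\ v_i/\rho]\right|\leq \frac{k+1}{W}.
\]
\end{lem}

\begin{proof}
By \eqref{eq: invariance} and \eqref{eq: commute}, the first integral is within $1/H$ of $\int\prod(D_\rho F_i)[\rho u_i,v_i/\rho]$. Replace $D_\rho F_i$ by $F_i$ one factor at a time. Each replacement costs at most $1/W$, since translations preserve the measure and the other factors are bounded by $1$.
\end{proof}

\section{Bounds on the averaging operators}

\subsection{Low and high frequencies}

Let $\kappa$ be the distribution of the difference of two independent uniform elements of $[W^3]$. Every atom of $\kappa$ has mass at most $W^{-3}$. Define
\[
A_1F=\E_{s\sim\kappa}F[s,0],\qquad A_2F=\E_{s\sim\kappa}F[0,s].
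\]
These Fej\'er averages play the role of a Littlewood--Paley projection to low frequencies. The group action forces the remaining high frequency part to have the following property.

\begin{dfn}
A function $h:\Omega\to[-1,1]$ is \textbf{uncorrelated} if $|\langle h,h[0,n]\rangle|\leq 1/W$ for all integers $n$ with $0<|n|\leq W^2$.
\end{dfn}

\begin{lem}
\label{lem: split}
Let $f(\lambda,x)=1_E(x)$. Then $A_2f$ is balanced and $\|(A_2f)[0,1]-A_2f\|_2\leq 1/W$. Moreover, $f-A_2f$ is balanced and uncorrelated.
\end{lem}

\begin{proof}
Let $\phi(s)=\langle f,f[0,s]\rangle$. Since $D_\rho f=f$, we may apply \eqref{eq: commute} and \eqref{eq: invariance} with $\rho=1/s$ to get $|\phi(s)-\phi(1)|\leq 1/H$ for every nonzero rational $s$ of height at most $H$. Consequently, if $\sigma$ is a random rational number that vanishes with probability at most $W^{-3}$ and otherwise has height at most $H$, then
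\begin{equation}
\label{eq: flat}
\E\,\phi(\sigma)=\phi(1)+O(W^{-3}).
\end{equation}

Write $g=A_2f$. Let $\rho$ have height at most $W^3$, let $n$ be an integer with $0<|n|\leq W^2$, and let $s,s'$ be independent with distribution $\kappa$. By \eqref{eq: commute}, $D_\rho g=\E f[0,s/\rho]$. The inner products
\[
\langle g,g\rangle,\quad\langle g,D_\rho g\rangle,\quad\langle D_\rho g,D_\rho g\rangle,\quad\langle g,g[0,n]\rangle,\quad\langle f,g[0,\pm n]\rangle,\quad\langle f,f[0,n]\rangle
\]
are equal to $\E\,\phi(\sigma)$ with $\sigma$ equal, respectively, to
\[
s-s',\quad s/\rho-s',\quad (s-s')/\rho,\quad s-s'+n,\quad s\pm n,\quad n.
\]
Each of these vanishes with probability at most $W^{-3}$ and otherwise has height at most $2W^6\leq H$. So all of the inner products equal $\phi(1)+O(W^{-3})$. Expanding, we find that
\[
\|D_\rho g-g\|_2^2,\qquad \|g[0,1]-g\|_2^2,\qquad \big\langle f-g,\ (f-g)[0,n]\big\rangle
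\]
are all $O(W^{-3})$. Finally, $f$ and $g$ take values in $[0,1]$ and $D_\rho f=f$. The lemma follows because $W$ is large.
\end{proof}

\subsection{Averages over squares}

We need two facts about quadratic exponential sums. The first is a weak form of Weyl's inequality.

\begin{lem}
\label{lem: Weyl}
Let $J\geq U^3$ be an integer and let $\theta,\theta'\in\R$. If $|\E_{j\in[J]}\,e(\theta j^2+\theta' j)|\geq 1/U$, then there is a positive integer $q\lesssim U^2$ with $\|q\theta\|_\T\lesssim U^2/J$.
\end{lem}

\begin{proof}
For any positive integer $Q\leq J$, van der Corput's inequality and the formula for a geometric sum give
\[
\frac1{U^2}\lesssim \frac1Q+\frac1Q\sum_{1\leq l<Q}\min\left(1,\frac{1}{J\|2l\theta\|_\T}\right).
\]
Take $Q$ to be a sufficiently large constant multiple of $U^2$. Then some term of the sum is $\gtrsim U^{-2}$, and we take $q=2l$.
\end{proof}

The second fact lets us replace an average over squares by an average over an interval.

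\begin{lem}
\label{lem: squares}
Let $\Psi:\Z\to[0,\infty)$ have the form $\Psi(X)=\int_\T e(X\zeta)\,d\sigma(\zeta)$, where $\sigma$ is a complex measure of total variation at most $1$. Let $K$ be a positive integer and let $L=3KW^2$. Then
\[
\E_{w\in[W]}\Psi(w^2)\lesssim K^{-1/4}+K^2(\log W)\,\E_{|X|\leq L}\Psi(X).
\]
\end{lem}

\begin{proof}
Let $S(\zeta)=\E_{w\in[W]}\,e(w^2\zeta)$, so that the left side is $\int S\,d\sigma$. Write $S=S_0+S_1$, where
\[
S_0=S\cdot(1-|S|^4)^K.
\]
We have $|S_0|\leq |S|e^{-K|S|^4}\leq K^{-1/4}$, so $|\int S_0\,d\sigma|\leq K^{-1/4}$.

The function $S_1$ is a trigonometric polynomial $\sum_{|X|\leq L}\omega(X)e(X\zeta)$, and $|S_1|\leq K|S|^4$. Now $W^4\int_\T|S|^4$ counts the solutions of $w_1^2-w_2^2=w_3^2-w_4^2$ in $[W]$. Factoring both sides, this is at most the number of integer solutions of $x_1x_2=x_3x_4$ with $|x_i|\leq 2W$, which is classically $O(W^2\log W)$. Hence $|\omega(X)|\lesssim KW^{-2}\log W$. Since $\Psi\geq0$,
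\[
\left|\int S_1\,d\sigma\right|=\Bigg|\sum_{|X|\leq L}\omega(X)\Psi(X)\Bigg|\lesssim K^2(\log W)\,\E_{|X|\leq L}\Psi(X).\qedhere
\]
\end{proof}

We now estimate the quadratic pattern that will arise from the group action. Curvature enters through the fact that no three points of a hyperbola are collinear. From here to the end of Section 3 we abbreviate $F[0,v]$ to $F[v]$.

\begin{lem}
\label{lem: pattern}
Let $h$ be uncorrelated. Fix distinct $n_1,n_2\in[U]$ and $u\in[2U]$, and for $m\in[U]$ let
\[
b(m)=(b_1(m),b_2(m))=\frac{u^2}{n_2-n_1}\left(\frac1{n_1+m},\ \frac1{n_2+m}\right).
\]
Then
\[
\E_{w,w'\in[W]}\int\Big|\E_{m\in[U]}\,h\big[b_1(m)w^2\big]\,h\big[w'^2+b_2(m)w^2\big]\Big|^2\lesssim U^{-1/20}.
\]
\end{lem}

\begin{proof}
For $X\in\Z$, let
\[
\Psi(X)=\E_{w\in[W]}\int\Big|\E_{m\in[U]}\,h\big[b_1(m)w^2\big]\,h\big[X+b_2(m)w^2\big]\Big|^2\geq 0.
\]
Expanding the square shows that $\Psi(X)$ is an average of terms $\langle G_1,G_2[X]\rangle$, where $G_1,G_2$ are bounded by $1$ and do not depend on $X$. By the spectral theorem for the unitary operator $F\mapsto F[1]$, the function $\Psi$ has the form required in Lemma \ref{lem: squares}. We apply that lemma with $K=\lceil U^{1/5}\rceil$. Since $K^2(\log W)U^{-1/2}\lesssim U^{-1/20}$, it is enough to prove that
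\begin{equation}
\label{eq: goal}
\E_{|X|\leq L}\Psi(X)\lesssim U^{-1/2}\qquad\text{for every integer }L\geq W^2.
\end{equation}

\emph{Step 1: an action of $\Z^2$.} Let $\mathcal{H}=L^2(\Omega\times\Z)$, where each integer has mass $1/(2L+1)$. In the rest of this proof, unmarked norms and inner products are those of $\mathcal H$. View an element of $\mathcal{H}$ as a sequence $\Phi(X)$ of functions on $\Omega$. The formula
\[
(\mathcal{T}^s\Phi)(X)=\Phi(X+s_2-s_1)[s_1],\qquad s=(s_1,s_2)\in\Z^2,
\]
defines a unitary action of $\Z^2$ on $\mathcal H$. For a pair of rationals $z=(z_1,z_2)$, let
\[
\Phi_z(X)=h[z_1]\,h[X+z_2]\,1_{|X|\leq L}.
\]
Then $\|\Phi_z\|\leq 1$ and
\[
\E_{|X|\leq L}\Psi(X)=\E_{m,m'\in[U]}\,\E_{w\in[W]}\,\big\langle\Phi_{w^2b(m)},\ \Phi_{w^2b(m')}\big\rangle.
\]
The functions $\mathcal{T}^s\Phi_z$ and $\Phi_{z+s}$ differ only in the position of the cutoff, so
\begin{equation}
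\label{eq: shift}
\|\mathcal{T}^s\Phi_z-\Phi_{z+s}\|\lesssim (|s|/L)^{1/2}.
\end{equation}

\emph{Step 2: moving $w$.} Let $J=U^{90}$. For each pair $m,m'$, set
\[
\Delta=(n_2-n_1)^2(n_1+m)(n_2+m)(n_1+m')(n_2+m')\leq 16U^6,
\]
so that $\Delta b(m)$ and $\Delta b(m')$ lie in $\Z^2$. For $j\in[J]$, replacing $w$ by $w+\Delta j$ changes the average over $w$ by $O(\Delta J/W)=O(U^{-4})$. Put
\[
Y_j=(w+\Delta j)^2-w^2=2w\Delta j+\Delta^2j^2.
\]
Since $|b(m)|\lesssim U^2$, the vectors $Y_jb(m)$ and $Y_jb(m')$ lie in $\Z^2$ and have length $O(U^8JW)=O(U^{198})$. As $L\geq U^{200}$, it follows from \eqref{eq: shift} and unitarity that
\[
\big\langle\Phi_{(w+\Delta j)^2b(m)},\ \Phi_{(w+\Delta j)^2b(m')}\big\rangle=\big\langle\Phi_{w^2b(m)},\ \mathcal{T}^{Y_j(b(m')-b(m))}\Phi_{w^2b(m')}\big\rangle+O(1/U).
\]
Averaging over $j$ gives
\begin{equation}
\label{eq: V}
\E_{|X|\leq L}\Psi(X)\leq \E_{m,w}\big\|\E_{m'}V_{m'}\big\|+O(1/U),\qquad V_{m'}=\E_{j\in[J]}\,\mathcal{T}^{Y_j(b(m')-b(m))}\Phi_{w^2b(m')}.
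\end{equation}

\emph{Step 3: almost orthogonality.} Fix $m$ and $w$. We claim that
\begin{equation}
\label{eq: orth}
|\langle V_{m'},V_{m''}\rangle|\lesssim 1/U\qquad\text{whenever $m,m',m''$ are distinct.}
\end{equation}
The remaining pairs $(m',m'')$ form a proportion at most $3/U$, so \eqref{eq: orth} and \eqref{eq: V} imply \eqref{eq: goal}.

Under the spectral theorem for $\mathcal{T}$, the average defining $V_{m'}$ acts as multiplication by
\[
S_{m'}(\xi)=\E_{j\in[J]}\,e\big(Y_j\,(b(m')-b(m))\cdot\xi\big),\qquad \xi\in\T^2.
\]
The coefficient of $j^2$ in the phase is $\mathbf{a}_{m'}\cdot\xi$, where $\mathbf{a}_{m'}=\Delta^2(b(m')-b(m))$ is an integer vector of length $O(U^{14})$. This vector is a nonzero multiple of
\[
\big((n_2+m)(n_2+m'),\ (n_1+m)(n_1+m')\big).
\]
Since $n_1\neq n_2$, the ratio $(n_2+m')/(n_1+m')$ determines $m'$. Hence $\mathbf{a}_{m'}$ and $\mathbf{a}_{m''}$ are linearly independent.

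Suppose that $|S_{m'}(\xi)S_{m''}(\xi)|\geq 1/U$, so that both factors have modulus at least $1/U$. By Lemma \ref{lem: Weyl}, there are linearly independent vectors $\mathbf{c}',\mathbf{c}''\in\Z^2$ of length $O(U^{16})$ with
\[
\|\mathbf{c}'\cdot\xi\|_\T,\ \|\mathbf{c}''\cdot\xi\|_\T\lesssim U^2/J.
\]
Eliminating $\xi_2$, we see that $q=|\det(\mathbf{c}',\mathbf{c}'')|$ satisfies $1\leq q\leq U^{33}$ and $\|q\xi_1\|_\T\lesssim U^{18}/J=U^{-72}$. With $M=U^{70}$, this gives $|\E_{l\in[M]}\,e(ql\xi_1)|\geq 1/2$. Therefore, for every $\xi$,
\[
|S_{m'}(\xi)S_{m''}(\xi)|\leq \frac1U+2\sum_{q\leq U^{33}}\big|\E_{l\in[M]}\,e(ql\xi_1)\big|.
\]
Let $z=w^2b(m')$. By Cauchy--Schwarz, $|\langle V_{m'},V_{m''}\rangle|$ is at most the $L^2$ norm of $S_{m'}\overline{S_{m''}}$ with respect to the spectral measure of $\Phi_z$. Hence
\[
|\langle V_{m'},V_{m''}\rangle|\leq \frac1U+2\sum_{q\leq U^{33}}\big\|\E_{l\in[M]}\,\mathcal{T}^{(ql,0)}\Phi_z\big\|.
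\]
We have $qM\leq U^{103}\leq W^2$. Using \eqref{eq: shift}, the bound $|h|\leq 1$, and the fact that $h$ is uncorrelated, each norm in the sum is
\[
\lesssim \left(\frac{qM}{L}\right)^{1/2}+\big\|\E_{l\in[M]}\,h[ql]\big\|_2\leq U^{-48}+\left(\frac1M+\frac1W\right)^{1/2}\lesssim U^{-35}.
\]
This proves \eqref{eq: orth}.
\end{proof}

\subsection{The smoothing estimate}

The next theorem is loosely analogous to the Sobolev bound for the generalized Radon transform used in \cite{GM21}.

\begin{thm}
\label{thm: smoothing}
Let $f$ and $h$ be balanced, and suppose that $h$ is uncorrelated. Then
\[
\left|\int f\cdot f[1,0]\cdot h[0,1]\right|\lesssim U^{-1/160}.
\]
\end{thm}

\begin{proof}
Call the integral $I$. Let $n,m\in[U]$ and $w\in[W]$ be independent and uniform, and put
\[
a=\frac{n+m}{w}.
\]
Let $a'=u/w'$ be an independent copy of $a$, where $u\in[2U]$ is the numerator and $w'$ is uniform in $[W]$. By Lemma \ref{lem: rescale} with $\rho=a$, followed by a translation,
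\[
I=\int f\cdot\E_a\big(f[-a,0]\,h[-a,1/a]\big)+O(1/W).
\]
Applying Cauchy--Schwarz and translating by $(a,0)$, we obtain
\[
I^2\lesssim \E_{a,a'}\int f\cdot h[0,1/a]\cdot f[a-a',0]\cdot h[a-a',1/a']+\frac1W.
\]

We now use the group action a second time. The event $a=a'$ has probability at most $1/W$. Otherwise $\rho=1/(a-a')$ has height at most $W^2$. Writing $z=a/a'$, Lemma \ref{lem: rescale} shows that the last integral is
\[
\int f\cdot h[0,1-1/z]\cdot f[1,0]\cdot h[1,z-1]+O(1/W).
\]
The horizontal shift no longer depends on $a$ or $a'$. Translate by $(0,-1)$, and set $F_1=f[0,-1]\,f[1,-1]$ and $F_2=h[1,-2]$. This gives
\begin{equation}
\label{eq: onedim}
I^2\lesssim\left|\E_{a,a'}\int F_1\cdot F_2[z]\cdot h[-1/z]\right|+\frac1W.
\end{equation}

Next write $z=(n+m)\beta$, where $\beta=w'/(wu)$ is independent of $n$ and $m$. After translating vertically by $-n\beta$, the integral in \eqref{eq: onedim} becomes
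\[
\int F_1[-n\beta]\cdot F_2[m\beta]\cdot h[-p(n,m)],\qquad p(n,m)=n\beta+\frac{1}{(n+m)\beta}.
\]
The first factor does not depend on $m$, and the second does not depend on $n$. For real functions with $|A|,|B|\leq1$, two applications of Cauchy--Schwarz give the box norm inequality
\[
\big|\E_{n,m}A(n)B(m)G(n,m)\big|^4\leq \E_{n_1,n_2,m_1,m_2}\prod_{i,j\in\{1,2\}}G(n_i,m_j).
\]
We apply this for each $\beta$ and at each point of $\Omega$. By Jensen's inequality,
\begin{equation}
\label{eq: box}
I^8\lesssim \E_{u,w,w'}\,\E_{n_1,n_2,m_1,m_2\in[U]}\int\prod_{i,j\in\{1,2\}}h[-p(n_i,m_j)]+\frac1W.
\end{equation}

Only the function $h$ remains, and we use the group action a third time. The terms with $n_1=n_2$ contribute $O(1/U)$. For $n_1\neq n_2$, apply Lemma \ref{lem: rescale} with
\[
\frac1\rho=-\frac{ww'u}{n_2-n_1},
\]
which has height at most $W^3$. The shift $-p(n_i,m_j)$ is replaced by
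\[
\frac{n_iw'^2}{n_2-n_1}+\frac{u^2w^2}{(n_2-n_1)(n_i+m_j)}=\frac{n_iw'^2}{n_2-n_1}+b_i(m_j)w^2,
\]
with $b_i$ as in Lemma \ref{lem: pattern}. Translate vertically by $-n_1w'^2/(n_2-n_1)$. For fixed $u,n_1,n_2$, the average in \eqref{eq: box} is then
\[
\E_{w,w'}\int\Big|\E_m\,h\big[b_1(m)w^2\big]\,h\big[w'^2+b_2(m)w^2\big]\Big|^2+O(1/W).
\]
By Lemma \ref{lem: pattern}, we conclude that $I^8\lesssim U^{-1/20}$.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem \ref{thm: count}}

If $H$ is bounded, the theorem holds after enlarging $C$. We may therefore use the results of Sections 2 and 3. Let $f(\lambda,x)=1_E(x)$, and let $\Lambda$ be the count \eqref{eq: count}. Split the last factor using $f=A_2f+(f-A_2f)$. By Lemma \ref{lem: split} and Theorem \ref{thm: smoothing},
\[
\Lambda=\int f\cdot f[1,0]\cdot A_2f+O(U^{-1/160}).
\]
The functions $f$ and $A_2f$ are balanced. By Lemma \ref{lem: rescale}, we may replace $f[1,0]$ by $f[s,0]$ for any integer $s$ with $0<|s|\leq W^3$, at a cost of $O(1/W)$. Averaging over $s\sim\kappa$, and recalling that $\kappa(0)=W^{-3}$, we get
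\begin{equation}
\label{eq: main}
\Lambda=\int f\cdot A_1f\cdot A_2f+O(U^{-1/160}).
\end{equation}

It remains to bound the main term. Let $G=\E_{s\in[W^3]}f[s,0]$, so that $A_1f=\E_{s\in[W^3]}G[-s,0]$. On the set $\{f=1\}$, each $G[-s,0]$ is positive. By convexity and translation invariance,
\[
\int_{\{f=1\}}\frac{1}{A_1f}\leq \E_{s\in[W^3]}\int_{\{f=1\}}\frac{1}{G[-s,0]}=\E_{s\in[W^3]}\int_{\{G>0\}}\frac{f[s,0]}{G}\leq 1.
\]
The same bound holds for $A_2f$. H\"older's inequality now gives
\[
\alpha^3=\left(\int f\right)^3\leq\left(\int f\cdot A_1f\cdot A_2f\right)\left(\int_{\{f=1\}}\frac1{A_1f}\right)\left(\int_{\{f=1\}}\frac1{A_2f}\right)\leq\int f\cdot A_1f\cdot A_2f.
\]
Together with \eqref{eq: main}, this proves the theorem with $c=1/112000$. \qed

\subsection{Proof of Theorem \ref{thm: density}}

We begin with $d=2$. Let $c,C$ be the constants of Theorem \ref{thm: count}, and let $H\geq 2$ be the least integer with $CH^{-c}<(\alpha/16)^3$. Since $\alpha\leq 1/2$, we have $H\leq\alpha^{-O(1)}$. Take $t_0=t_H$, so that $t_0\leq 4^{4H^3}\leq\exp(\alpha^{-C_2})$ for a suitable absolute constant $C_2$.

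Let $t$, $N$ and $E$ be as in the theorem. By Bertrand's postulate there is a prime $P$ with $2N<P<4N$. Then $P>t\geq t_H>H$, and the image of $E$ in $\F_P^2$ has density at least $\alpha/16$. Apply Theorem \ref{thm: count} with the measure from Lemma \ref{lem: divisors}. The count is positive, so there are an integer $a$ dividing $t_H$ and points $x,y,z\in E$ with
\[
y-x\equiv ae^1,\qquad z-x\equiv (t/a)e^2\pmod P.
\]
Both $a$ and $t/a$ are integers of absolute value at most $N$. The coordinates of $y-x$ and $z-x$ have absolute value less than $N$, and $P>2N$. So the congruences are equalities, and $(x,y,z)$ is a corner of determinant $t$. \\

Now let $d\geq3$. Put $K=\lceil 4d/\alpha\rceil$ and $\alpha'=\frac12\alpha K^{2-d}$. Let $t_0'$ be the integer given by the planar case for density $\alpha'$, and take
\[
t_0=(K!)^{d-2}\,t_0'.
\]
Then $K\leq t_0\leq\exp(\alpha^{-C_d})$ for a suitable $C_d$.

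For each $i\geq 3$, cut every line of $[N]^d$ parallel to $e^i$ into at most $2N/K$ intervals of length at most $K$. Discard from $E$ every point that is the last point of $E$ in one of these intervals. This removes at most $2(d-2)N^d/K\leq \alpha N^d/2$ points. For each remaining point $x$, there are $a_3,\dots,a_d\in[K]$ with $x+a_ie^i\in E$ for all $i\geq3$.

By the pigeonhole principle, a single choice of $a_3,\dots,a_d$ works for all points in a set $E'\subset E$ with $|E'|\geq\alpha'N^d$. Some plane parallel to $e^1$ and $e^2$ contains at least $\alpha'N^2$ points of $E'$. The integer $t/(a_3\cdots a_d)$ is a multiple of $t_0'$ and is at most $N$. By the planar case, $E'$ contains points $x$, $x+a_1e^1$, $x+a_2e^2$ with $a_1a_2=t/(a_3\cdots a_d)$. Adding the points $x+a_ie^i$ for $i\geq 3$ gives a corner of determinant $t$ in $E$. \qed

\subsection{Proof of Theorem \ref{thm: coloring}}

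Let $t=t_0$ be given by Theorem \ref{thm: density} with $\alpha=1/r$. In any $r$-coloring of $[t]^d$, some color class has at least $t^d/r$ points. Theorem \ref{thm: density} with $N=t$ gives (i).

For (ii), let $\ell=(d!/t)^{1/d}$. Since $\ell t\leq dt\leq R$, the map $x\mapsto(\ell x,0)$ sends $[t]^d$ into $[0,R]^n$. Pull the coloring back by this map and apply (i). The image of the resulting corner is a monochromatic right $d$-simplex of volume $\ell^dt/d!=1$. \qed

\subsection{Proof of Theorem \ref{thm: sharpness}}

We use the symmetric Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}. Suppose that each of finitely many events has probability at most $\pi$ and is mutually independent of all but at most $D$ of the others. If $e\pi(D+1)\leq 1$, then with positive probability none of the events occurs.

Let $t=T_d(r)$, and let $p$ be a prime that does not divide $t$. Color $\F_p^d$ at random with $r$ colors. A corner of determinant $\pm t$ in $\F_p^d$ consists of $d+1$ distinct points, so it is monochromatic with probability $r^{-d}$. Each point belongs to at most $2(d+1)p^{d-1}$ such corners. Hence each corner meets at most $2(d+1)^2p^{d-1}$ of them, counting itself. If
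\begin{equation}
\label{eq: LLL}
2e(d+1)^2p^{d-1}\leq r^d,
\end{equation}
then some coloring of $\F_p^d$ has no monochromatic corner of determinant $\pm t$. Its periodic extension to $\Z^d$ has none either, which contradicts the definition of $t$.

It follows that every prime satisfying \eqref{eq: LLL} divides $T_d(r)$. By Chebyshev's estimate, the product of these primes is at least $\exp(c_d\,r^{d/(d-1)})$ once $r$ is large. The remaining values of $r$ are covered by decreasing $c_d$, since coloring by the parity of $x_1$ shows that $T_d(r)\geq2$. \qed

\end{document}
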